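# Agnostic tomography of shallow circuit states on lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** A state prepared by a constant-depth circuit on a lattice can be learned from copies in polynomial time. We remove the promise that the unknown state has this form. Given copies of an arbitrary $n$-qubit state, we find in time $2^{\mathrm{poly}(1/\varepsilon)}\mathrm{poly}(n)$ a constant-depth circuit with resets whose output has overlap within $\varepsilon$ of that of the best depth-$d$ circuit. The result holds in every lattice dimension and for every value of the best overlap. We also obtain a list decoder for shallow states, an algorithm for learning their mixtures and a tolerant test of circuit depth.

## 1. Introduction

Quantum state tomography asks for a classical description of a state, given independent copies of it. On many qubits this is feasible only relative to a model class. The standard class of short-range entangled states is specified by the following data (see Section 2.1 for formal definitions):

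- *Lattice.* The $n$ qubits occupy sites of $\mathbb Z^D$.
- *Depth.* The state is obtained from $|0\rangle^{\otimes n}$ by $d$ layers of gates, where $d$ is a constant.
- *Gates.* Each gate is an arbitrary unitary on neighboring qubits. Neither the gates nor their layout is known.

If the unknown state belongs to this class, it can be learned in polynomial time [12, 13, 14]. In practice, however, noise and modeling error place the state outside the class, and its best approximation may have overlap well below $1$. This leads to the following problem.

- *Agnostic tomography of shallow states.* Given copies of an arbitrary state $\rho$, describe a state whose overlap with $\rho$ is within $\varepsilon$ of the largest overlap attained by a depth-$d$ state.

The algorithms for the realizable case rely on accurate local marginals, and these are no longer available. A state can have overlap $1/10$ with a shallow state and yet have very different marginals at every site.

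Here we solve the agnostic problem for all fixed $d$ and $D$. The running time is $2^{\mathrm{poly}(1/\varepsilon)}$ times a fixed polynomial in $n$. The output circuit has depth $(2D+1)d$, independently of $\varepsilon$. This is the depth that Landau and Liu [14] achieve in the realizable case.

### 1.1. Related work

Agnostic tomography was introduced by Grewal, Iyer, Kretschmer and Liang [10], who treated stabilizer product states. Chen, Gong, Ye and Zhang [8] treated stabilizer states. Bakshi et al. [3] found the closest *product* state, which is the case of depth zero, in time $n^{\mathrm{poly}(1/\varepsilon)}$. They name low-depth circuit states among the richer classes toward which their result is a step. Bao, Helsen and Nguyen [4] recently improved the time for product states to $2^{\mathrm{poly}(1/\varepsilon)}\mathrm{poly}(n)$.

Agnostic learners are also known for matrix product states and tree tensor networks [3, 6], and for other tensor networks at a cost governed by the underlying graph [5]. They cover shallow states when $D=1$. On a cube in dimension $D\ge2$, a shallow state can have Schmidt rank $2^{\Omega(n^{1-1/D})}$ across any given balanced cut. To our knowledge, no polynomial-time algorithm for our problem was known for $D\geq 2$, even for constant $\varepsilon$ and with no restriction on the form of the output. The learners of [12, 13, 14], and the learner for shallow channel circuits in [11], assume that the state lies in the model class.

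Several ingredients of our proof have appeared before.

- The final circuit is assembled by the replacement process of Landau and Liu [14].
- Arulandu, Diakonikolas, Kane and Li [1] applied robust mean estimation to Pauli measurements, for states close to a product state. We use its list-decoding counterpart [7, 9].
- Separating a hidden component through the concentration of many far-apart local statistics is a technique used for Markov models on trees by Steel and Székely [17] and Mossel and Roch [15].
- The averaging over shifted grids is Baker's [2].
- Expanding around a reference product state, truncating to low weight and searching a low-dimensional subspace are ideas from [3].

The main new step is a reduction from shallow states to product states over large cells. It works although the local marginals are known only up to a total error much larger than $1$.

## 2. Definitions and results

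### 2.1. Basic definitions

Fix integers $D,d\ge1$. Let $\Lambda\subset\mathbb Z^D$ be any set of $n\ge3$ sites, with one qubit at each site. Distances are measured in $\ell_\infty$, and $R^{+t}$ is the set of sites of $\Lambda$ within distance $t$ of $R$.

**Definition 2.1 (Shallow state).** A *circuit of depth $t$* has $t$ layers. Each layer consists of disjoint gates, acting on one site or on two sites at distance $1$. We let $\mathcal S_t$ be the set of vectors $U|0\rangle$ with $U$ of depth $t$, and we set
$$\mathrm{OPT}_d(\rho)=\max_{\psi\in\mathcal S_d}\langle\psi|\rho|\psi\rangle .$$

**Definition 2.2 (Reset circuit).** A *reset circuit* may in addition reset qubits to $|0\rangle$ between layers. We let $\mathcal R_t$ be the set of density matrices produced from $|0\rangle$ by reset circuits with $t$ layers of gates.

Our circuits use $D$ rounds of resets. Equivalently, they use at most $D$ ancilla qubits per site.

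*Some notation.* We write $[v]=|v\rangle\langle v|$ and $\|v\|_\rho=\langle v|\rho|v\rangle^{1/2}$. The latter is a seminorm bounded by $\|v\|$. The projector onto the states in which every qubit of $R$ is $0$ is $\Pi_R$. The marginal of a state $\varphi$ on $R$ is $\varphi_R$.

Implied constants and the polynomials $\mathrm{poly}(1/\varepsilon)$ depend only on $d$ and $D$. The degree of $\mathrm{poly}(n)$ is absolute. As usual, arbitrary two-qubit gates are allowed, and we suppress the exponentially small rounding errors of classical linear algebra.

### 2.2. Main results

Throughout, $\varepsilon,\delta\in(0,1/2)$.

**Theorem 1 (Agnostic tomography).** *There is an algorithm that, given copies of an arbitrary state $\rho$ on $\Lambda$, runs in time $2^{\mathrm{poly}(1/\varepsilon)}\mathrm{poly}(n,\log(1/\delta))$ and outputs a circuit for a state $\sigma\in\mathcal R_{(2D+1)d}$. With probability at least $1-\delta$,*
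$$\mathrm{Tr}(\sigma\rho)\ge\mathrm{OPT}_d(\rho)-\varepsilon\qquad\text{and}\qquad\mathrm{Tr}(\sigma^2)\ge1-\varepsilon .$$

The second inequality says that the output is nearly pure. The theorem follows from a statement about every shallow state that correlates with $\rho$.

**Theorem 2 (List decoding).** *Within the same time bound one can compute a list of at most $(2\log n)^{\mathrm{poly}(1/\varepsilon)}$ states in $\mathcal R_{(2D+1)d}$ with the following property. Fix any $\psi\in\mathcal S_d$ with $\langle\psi|\rho|\psi\rangle\ge\varepsilon$. With probability at least $1-\delta$, there are a member $\sigma$ of the list, a unit vector $\chi$ and a scalar $|\gamma|\le1$ such that*
$$\|\sigma-[\chi]\|_1\le\varepsilon\qquad\text{and}\qquad\|\psi-\gamma\chi\|_\rho\le\varepsilon .$$

**Theorem 3 (Mixtures).** *Suppose that $\rho$ is a mixture of at most $k$ states of $\mathcal S_d$. In time $2^{\mathrm{poly}(k/\varepsilon)}\mathrm{poly}(n,\log(1/\delta))$ one can find a mixture $\hat\rho$ of $k$ states of $\mathcal R_{(2D+1)d}$ such that $\|\rho-\hat\rho\|_1\le\varepsilon$ with probability at least $1-\delta$.*

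No separation of the components and no lower bound on their weights is needed.

**Corollary 2.1 (Tolerant testing).** *For any threshold $a$, within the time bound of Theorem 1 and with error probability at most $\delta$, one can distinguish between the cases*

1. *$\mathrm{OPT}_d(\rho)\ge a$;*
2. *$\mathrm{Tr}(\sigma\rho)\le a-\varepsilon$ for all $\sigma\in\mathcal R_{(2D+1)d}$.*

Landau and Liu [14] give such a test for states promised to be exactly shallow in the first case. Finally, the hardness result of [3] shows that the dependence on $\varepsilon$ cannot be polynomial.

**Proposition 2.2 (Hardness).** *Fix $t$. Suppose that an algorithm running in time $\mathrm{poly}(n,1/\varepsilon)$ outputs, with probability at least $2/3$, a circuit for some $\sigma\in\mathcal R_t$ with $\mathrm{Tr}(\sigma\rho)\ge\mathrm{OPT}_d(\rho)-\varepsilon$. Then $\mathsf{NP}\subseteq\mathsf{BQP}$.*

### 2.3. Proof overview

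Let $\psi$ be a shallow state with overlap at least $\varepsilon$. Far-apart local observables are independent in $\psi$, so their normalized linear combinations have bounded variance. When they are measured on $\rho$, a fraction $\Omega(\varepsilon)$ of the outcomes inherits this concentration.

> **Step 1.** List-decode the local marginals of $\psi$, up to a squared error $K=\mathrm{poly}(1/\varepsilon)$ summed over the whole lattice; see Lemma 4.1.

This error does not grow with $n$, but it is too large to control the overlap. We therefore cut the lattice into cells of side $L\gg K$, separated by walls of constant thickness. For some shift of the grid, the walls carry only $O(K/L)$ of the error.

> **Step 2.** In each cell, separately, fit a depth-$d$ circuit to the rough marginals and undo it; see Lemmas 4.2 and 4.3.

The circuits of different cells need not be compatible. Still, since the walls are accurate, this turns $\psi$ approximately into a product over the interiors of the cells, tensored with one state on the walls. Any other choice of local circuits that fits the walls changes only the factors of this product. Every such choice can also be glued into one shallow reset circuit (Lemma 3.6).

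> **Step 3.** Search over the resulting product states. Up to a small error, the overlap with $\rho$ depends on $\mathrm{poly}(1/\varepsilon)$ cells, as many linear statistics of the other cells, and one norm; see Lemma 3.7.

> **Step 4.** Glue each candidate and compare the results by swap tests.

## 3. Main lemmas

### 3.1. Useful lemmas

We use two known algorithms.

**Lemma 3.1 (List-decodable mean estimation; [9], Theorem 3.3).** *There is a polynomial-time algorithm that takes a finite multiset $T\subset\mathbb R^p$ and parameters $0<\alpha<1/2$ and $v>0$, and returns $O(\alpha^{-2})$ vectors with the following property. If $S\subseteq T$ has $|S|\ge\alpha|T|$ and covariance at most $vI$, then one of the vectors is within distance $O(\sqrt{v/\alpha}\,\log(1/\alpha))$ of the mean of $S$.*

**Lemma 3.2 (Polynomial systems; [16]).** *Consider $t\geq 2$ polynomial equations and inequalities of degree at most $e$ in $p$ real variables, with rational coefficients of bit length at most $b$. Solvability can be decided in time $(te)^{O(p)}\mathrm{poly}(b)$.*

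If there is a solution in $[-1,1]^p$, bisection then locates one to within $2^{-b}$ using $O(pb)$ such decisions.

We also use, without further comment, the union bound $1-\prod_jH_j\preceq\sum_j(1-H_j)$ for commuting projectors $H_j$.

### 3.2. Local profiles

Let $U|_S$ be the circuit $U$ with all gates not contained in $S$ deleted. Suppose that $U$ has depth $t$ and that an operator $O$ is supported on $R$. Then $UOU^\dagger$ and $U^\dagger OU$ are supported on $R^{+t}$. They are unchanged if $U$ is replaced by $U|_S$, for any $S\supseteq R^{+t}$. In particular, in a state of $\mathcal S_t$, regions at mutual distance greater than $2t$ have a product joint marginal.

**Definition 3.1 (Profile).** For a depth-$d$ circuit $U$, let $m_x(U)$ be the vector of expectations in $U|0\rangle$ of all Pauli strings on $\{x\}^{+3d}$. The *profile* of $U$ is the array $m(U)=(m_x(U))_{x\in\Lambda}$. For two arrays of this shape, set
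$$\Delta_R(m,m')=\sum_{x\in R}\|m_x-m'_x\|_2^2 .$$
We write $U$ for $m(U)$ in the arguments of $\Delta_R$.

Note that $\Delta_R(m,m'')\le2\Delta_R(m,m')+2\Delta_R(m',m'')$. The next lemma bounds a probability by the *square* of a local error.

**Lemma 3.3 (Quadratic error).** *For depth-$d$ circuits $U,V$ and $R\subseteq\Lambda$,*
$$\big\|(1-U\Pi_RU^\dagger)V|0\rangle\big\|^2\le\Delta_R(U,V).$$

*Proof.* By the union bound we may assume $R=\{x\}$. The projector $H=V^\dagger U(1-\Pi_{\{x\}})U^\dagger V$ is supported on $B=\{x\}^{+2d}$. It annihilates $\varphi=V^\dagger U|0\rangle$, so $H\varphi_B=0$. Hence
$$\|H|0\rangle\|=\big\|H([0]_B-\varphi_B)|0\rangle_B\big\|\le\|[0]_B-\varphi_B\|_1 .$$
The states $[0]_B$ and $\varphi_B$ are the images, under one channel, of the marginals of $V|0\rangle$ and $U|0\rangle$ on $\{x\}^{+3d}$. Let $X$ be the difference of these two marginals, acting on $b$ qubits. The right-hand side is at most $\|X\|_1$, and
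$$\|X\|_1^2\le2^b\|X\|_2^2=\sum_{\mathsf P}|\mathrm{Tr}(\mathsf PX)|^2=\Delta_{\{x\}}(U,V),$$
where the sum is over Pauli strings. ∎

### 3.3. Reconstruction from local circuits

This subsection is the construction of Landau and Liu [14], with the error bound that we need. Put
$$s=2(D+1)d,\qquad g=2s+2d,\qquad\ell=(D+1)g .$$
For $0\le i\le D$, call an integer an *$i$-gap* if it is congruent modulo $\ell$ to one of $ig,\dots,ig+2d-1$. Deleting from $\mathbb Z^D$ all points having an $i$-gap as a coordinate leaves a union of cubes. Their nonempty intersections with $\Lambda$ are the *blocks of color $i$*.

Blocks have diameter less than $\ell$, and distinct blocks of one color are at distance greater than $2d$. An integer is within distance $s$ of an $i$-gap for only one $i$. Since a site has $D$ coordinates and there are $D+1$ colors,
$$\text{every set }\{x\}^{+s}\text{ is contained in some block.}\tag{1}$$

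Suppose that each block $A$ is given a depth-$d$ circuit $U_A$. Define $G_A=U_A\Pi_AU_A^\dagger$, and let $G_i$ be the product of the $G_A$ of color $i$. The factors of $G_i$ have disjoint supports.

**Lemma 3.4 (Reconstruction).** *From $(U_A)$ one can compute in polynomial time a circuit for a state $\sigma\in\mathcal R_{(2D+1)d}$ such that, for every unit vector $\chi$,*
$$\|\sigma-[\chi]\|_1\le4\sum_{i=0}^D\|(1-G_i)\chi\| .$$

*Proof.* Let $\Lambda_i$ be the union of the blocks of color $i$, and let $T_i$ be the tensor product of the circuits $U_A|_{A^{+d}}$ over these blocks. Let $\mathcal E_i$ be the channel that applies $T_i^\dagger$, resets $\Lambda_i$ and applies $T_i$.

We claim that $\mathcal E=\mathcal E_D\circ\cdots\circ\mathcal E_0$ is constant. The adjoint of $\mathcal E_i$ maps an operator supported on $R$ to one supported on $(R^{+d}\setminus\Lambda_i)^{+d}$. Suppose that the image of some operator under the adjoint of $\mathcal E$ acts nontrivially on a site $x$. Then, for every $i$, there is a site outside $\Lambda_i$ within distance $(2i+1)d\le s$ of $x$. This contradicts (1).

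Let $\sigma$ be the constant value of $\mathcal E$. Since $\mathcal E_0$ fixes the state $T_0|0\rangle$, we obtain $\sigma$ by applying $\mathcal E_1,\dots,\mathcal E_D$ to that state. This takes $(2D+1)d$ layers of gates.

Finally, $G_i=T_i\Pi_{\Lambda_i}T_i^\dagger$, so $\mathcal E_i$ fixes every state in the range of $G_i$. That range contains a pure state within trace norm $2\|(1-G_i)\chi\|$ of $[\chi]$. Thus $\|\mathcal E_i([\chi])-[\chi]\|_1\le4\|(1-G_i)\chi\|$. Channels contract the trace norm and $\sigma=\mathcal E([\chi])$, so the bound follows by telescoping. ∎

### 3.4. Cells and gluing

Let $r=\ell+4d$, and let $L>4r$ be an integer. For a *shift* $t\in\{0,\dots,L-1\}$, partition $\mathbb Z^D$ into cubes of side $L$ with corners in $(t,\dots,t)+L\mathbb Z^D$. A *cell* is a nonempty intersection of a cube with $\Lambda$. Let $\mathrm{lev}(x)$ be the distance from $x$ to the complement of its cube in $\mathbb Z^D$.

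The *wall* is $W=\{x\in\Lambda:\mathrm{lev}(x)\le2r\}$. For a cell $Q$, define
$$Y_Q=\{x\in Q:\mathrm{lev}(x)>r\},\qquad Z_Q=Q\setminus W,\qquad R_Q=Y_Q\setminus Z_Q,$$
$$Q^*=Q^{+r},\qquad\partial Q=Q^*\cap W .$$
We call $Z_Q$ the *core* and $R_Q$ the *ring* of $Q$. The following properties are immediate.

- **(G1)** Each site lies in at most $3^D$ of the sets $Q^*$.
- **(G2)** A set of diameter at most $r$ that meets $Z_Q$ is contained in $Y_Q$.
- **(G3)** Each site lies in $W$ for at most $4rD$ of the $L$ shifts.

Assign every block $A$ to a cell $Q(A)$ that it meets. Then $A\subseteq Q(A)^*$.

**Definition 3.2 (Selection).** A *selection* $\mathbf U=(U_Q)$ consists of one depth-$d$ circuit for each cell. We let $\sigma(\mathbf U)$ be the state of Lemma 3.4 for $U_A=U_{Q(A)}$. The selection is *$\eta$-matched* to a depth-$d$ circuit $V$ if
$$\sum_Q\Delta_{\partial Q}(U_Q,V)\le\eta .$$

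Blocks of one color are disjoint. So Lemmas 3.3 and 3.4 give, for $\psi=V|0\rangle$,
$$\|\sigma(\mathbf U)-[\psi]\|_1\le4(D+1)\Big(\sum_Q\Delta_{Q^*}(U_Q,V)\Big)^{1/2}.\tag{2}$$

Now fix a *reference selection* $\mathbf U^0$, and let
$$F=\bigotimes_QU_Q^0|_Q .$$
This is a depth-$d$ circuit, and $F\Pi_RF^\dagger=U^0_Q\Pi_R(U_Q^{0})^\dagger$ for all $R\subseteq Y_Q$. For a depth-$d$ circuit $U$, let $\tau_Q(U)$ be the marginal of $F^\dagger U|0\rangle$ on $Y_Q$. Let $\theta_Q(U)$ be a top unit eigenvector of its marginal on $Z_Q$. Both can be computed in time $2^{O(L^D)}$. We may take $\theta_Q(U_Q^0)=|0\rangle$.

**Lemma 3.5 (Purity of the cores).** *For every depth-$d$ circuit $U$, the vector $\theta=\theta_Q(U)$ satisfies*
$$\langle0_{R_Q},\theta|\,\tau_Q(U)\,|0_{R_Q},\theta\rangle\ge1-2\Delta_{\partial Q}(U,U_Q^0),\qquad1-|\langle0|\theta\rangle|^2\le\Delta_Q(U,U_Q^0).$$

*Proof.* Drop the subscript $Q$ from the regions. Let $\varphi=F^\dagger U|0\rangle$ and $p=\|(1-\Pi_R)\varphi\|^2$. By Lemma 3.3, $p\le\Delta_R(U,U_Q^0)$.

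Let $O=\Lambda\setminus Y$. The state $\varphi$ has depth $2d$, and by (G2) the distance from $Z$ to $O$ exceeds $4d$. Therefore
$$\varphi_Z\otimes\varphi_O=\varphi_{Z\cup O}\succeq[v],$$
where $v=\langle0|_R\,\varphi$ has squared norm $1-p$. It follows that the top eigenvalue of $\varphi_Z$ is at least $1-p$. The first claim is now the union bound for $\Pi_R$ and $[\theta]$, because $R\subseteq\partial Q$.

For the second claim, $\varphi_Z\preceq[\theta]+pI$, while $\langle0|\varphi_Z|0\rangle\ge1-\Delta_Z(U,U_Q^0)$ by Lemma 3.3. ∎

Write $\theta(\mathbf U)=\bigotimes_Q\theta_Q(U_Q)$. The next lemma is the reduction to product states. The same vector $\Omega$ serves for all selections, and the algorithm never needs to know it.

**Lemma 3.6 (Gluing).** *Suppose that $\mathbf U^0$ is $\eta$-matched to $V$, with $\eta\le1/4$. There is a unit vector $\Omega$ on the wall such that, for every selection $\mathbf U$ that is $\eta$-matched to $V$, the vector*
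$$\chi(\mathbf U)=F\big(\theta(\mathbf U)\otimes\Omega\big)$$
*satisfies $\|\sigma(\mathbf U)-[\chi(\mathbf U)]\|_1=O(\sqrt\eta)$.*

*Proof.* Let $\tilde\psi=F^\dagger V|0\rangle$. Project it onto $|0_{R_Q},\theta_Q(V)\rangle$ in every cell. By Lemma 3.5 this removes squared norm at most $2\eta$. After normalizing, we obtain a unit vector $\Omega$ on $W$, equal to $|0\rangle$ on every ring, with
$$\Big\|\tilde\psi-\Big(\bigotimes_Q\theta_Q(V)\Big)\otimes\Omega\Big\|\le2\sqrt\eta .\tag{3}$$

Let $\mathbf U$ be $\eta$-matched, put $y=\theta(\mathbf U)\otimes\Omega$, and fix a color $i$. The projectors $F^\dagger G_AF$ of this color commute. Each is supported on $A^{+2d}$, which has diameter at most $r$. There are two kinds of blocks.

*Blocks near a core.* If $A^{+2d}$ meets $Z_Q$, then $A^{+2d}\subseteq Y_Q$ by (G2), and $Q(A)=Q$. Let $H_Q$ be the product of the projectors of these blocks. It is supported on $Y_Q$ and fixes $F^\dagger U_Q|0\rangle$, so $H_Q\succeq\tau_Q(U_Q)$. On $Y_Q$, the state $y$ is the pure state $|0_{R_Q},\theta_Q(U_Q)\rangle$. Hence, by Lemma 3.5,
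$$\sum_Q\|(1-H_Q)y\|^2\le2\sum_Q\Delta_{\partial Q}(U_Q,U_Q^0)\le8\eta .$$

*Blocks in the wall.* For every other block, $A^{+2d}\subseteq W$ and $A\subseteq\partial Q(A)$. Let $H_W$ be the product of their projectors. By Lemma 3.3,
$$\|(1-H_W)\tilde\psi\|^2\le\sum_Q\Delta_{\partial Q}(U_Q,V)\le\eta .$$
Since $H_W$ acts only on the wall, (3) gives $\|(1-H_W)y\|=\|(1-H_W)\Omega\|\le3\sqrt\eta$.

Together, the two cases give $\|(1-G_i)\chi(\mathbf U)\|^2\le17\eta$. Apply Lemma 3.4. ∎

### 3.5. Searching over product states

We need to search over product states whose factors come from prescribed sets and obey a total budget.

Consider at most $n$ registers, each of dimension at most $q$ and with a basis vector $|0\rangle$. Register $j$ has a given set of at most $M$ *options*. An option $o$ has a unit vector $\theta(o)$ and a cost
$$c(o)\ge u(o):=1-|\langle0|\theta(o)\rangle|^2 .$$
Each register has a *default* option, whose vector is $|0\rangle$. A *choice* $\mathbf o=(o_j)$ has vector $\theta(\mathbf o)=\bigotimes_j\theta(o_j)$ and cost $\sum_jc(o_j)$.

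**Lemma 3.7 (Product search).** *Let $K\ge1$ and $0<\xi\le1/4$, and suppose that the default choice costs at most $K$. Given copies of a state $\omega$ of the registers, one can compute in time $(2M)^{\mathrm{poly}(K/\xi)}\mathrm{poly}(n,q,\log(1/\delta))$ at most $(2M)^{\mathrm{poly}(K/\xi)}$ choices, each of cost at most $4K$. With probability at least $1-\delta$, for every choice $\mathbf o$ of cost at most $K$, there are an output $\mathbf o'$ and a scalar $|\gamma|\le1$ with*
$$\|\theta(\mathbf o)-\gamma\theta(\mathbf o')\|_\omega\le7\xi .$$

*Proof.* Phases can be absorbed into $\gamma$, so assume $\langle0|\theta(o)\rangle\ge0$ for all options. Set
$$w=\frac{4K}{\xi^2},\quad\lambda=\frac{\xi^2}{8K},\quad k=\Big\lceil\frac{2w}\lambda\Big\rceil,\quad h=\frac\xi{\sqrt{2w}},\quad\kappa=\frac{h^2}{8(4k+1)^2},\quad\beta=\frac{\kappa\xi^2}K .$$
Note that $\kappa\le1/2$ and $\kappa K\le\xi$.

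*Truncation.* Let $N_j=1-[0]_j$, and let $P$ be the spectral projector of $\sum_jN_j$ for the interval $[0,w]$. Put $\omega'=P\omega P$. By Markov's inequality,
$$\|(1-P)\theta(\mathbf o)\|\le\xi\quad\text{for every choice of cost at most }4K.\tag{4}$$

*A quadratic form.* For $z=(z_j)$ with $z_j\perp|0\rangle$, define
$$\mathsf a(z)=\sum_j|z_j\rangle\langle0|_j,\qquad\Gamma(z)=\mathrm{Tr}\big(\mathsf a(z)^\dagger\omega'\mathsf a(z)\big).$$
This is a positive semidefinite Hermitian form on a space of dimension at most $nq$. For every vector $v$,
$$\|\mathsf a(z)v\|_{\omega'}^2\le\Gamma(z)\|v\|^2 .\tag{5}$$
The $j$th diagonal block of $\Gamma$ has trace $\mathrm{Tr}(\omega'N_j)$, so $\mathrm{Tr}\,\Gamma\le w$.

Each entry of $\Gamma$ has the form $\mathrm{Tr}(\omega PBP)$, where $B$ acts on at most two registers and $\|B\|\le1$. We estimate it by measuring $P$ and then the Hermitian or anti-Hermitian part of $B$. Estimate all entries to within $1/(2n^2q^2)$, keeping the matrix Hermitian, and add $1/(2nq)$ times the identity. With probability at least $1-\delta$, this gives
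$$\hat\Gamma\succeq\Gamma,\qquad\mathrm{Tr}\,\hat\Gamma\le2w .$$
We assume this event below. The algorithm stops if $\hat\Gamma$ is not positive semidefinite or has larger trace.

Let $\mathcal I$ be the set of registers whose diagonal block in $\hat\Gamma$ has trace greater than $\beta$, and let $\mathcal J$ be its complement. Then $|\mathcal I|\le2w/\beta$. Restrict $\hat\Gamma$ to $\mathcal J$, and let $\pi$ be the projector onto its eigenvectors with eigenvalue greater than $\lambda$. The rank of $\pi$ is at most $k$, and
$$\Gamma(z)\le2w\|\pi z\|^2+\lambda\|z\|^2\quad\text{for }z\text{ supported on }\mathcal J.\tag{6}$$

*The search.* Call an option for a register in $\mathcal J$ *light* if $u(o)\le\kappa$. Its vector is then proportional to $|0\rangle+z(o)$, where $z(o)\perp|0\rangle$ and $\|z(o)\|^2\le2u(o)\le2\kappa$.

Cover the ball of radius $\sqrt{2K}$ in the range of $\pi$ by $2^{\mathrm{poly}(K/\xi)}$ cubes of diameter $h/2$. For each cube $\mathcal C$, consider the following linear program. Its variables are one probability distribution on the light options of each $j\in\mathcal J$:
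$$\text{minimize }\sum_{j\in\mathcal J}\mathbb E\|z(o_j)\|^2\quad\text{subject to}\quad\sum_{j\in\mathcal J}\mathbb E\,c(o_j)\le2K,\quad\pi\big((\mathbb E\,z(o_j))_{j\in\mathcal J}\big)\in\mathcal C .$$
If it is feasible, take an optimal vertex. Apart from normalization and nonnegativity, there are at most $4k+1$ real constraints. So all but at most $4k+1$ of the distributions are point masses. Replace the exceptional ones by the default option.

This gives options on $\mathcal J$ of total cost at most $3K$. Their vector $z'$ has $\|z'\|^2$ at most the value of the program, and $\pi z'$ is within $(4k+1)\sqrt{2\kappa}=h/2$ of $\mathcal C$. Combine them with every choice on $\mathcal I$ of cost at most $K$, and output the results. The bounds on time, number and cost follow.

*Removing options that are not light.* Let $\mathbf o$ cost at most $K$, and let $\mathcal H\subseteq\mathcal J$ be the set of registers where it is not light. Then $|\mathcal H|\le K/\kappa$. Let $\mathbf o''$ be obtained by using the defaults on $\mathcal H$. With $\Pi=\prod_{j\in\mathcal H}[0]_j$, we have $\Pi\theta(\mathbf o)=\gamma_1\theta(\mathbf o'')$ for some $\gamma_1\in[0,1]$. Moreover,
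$$\|\theta(\mathbf o)-\gamma_1\theta(\mathbf o'')\|_{\omega'}^2\le\mathrm{Tr}\big(\omega'(1-\Pi)\big)\le|\mathcal H|\beta\le\xi^2 .\tag{7}$$

*Comparison with an output.* Let $z=(z(o_j''))_{j\in\mathcal J}$, so that $\|z\|^2\le2K$. The options of $\mathbf o''$ are feasible for the program of a cube containing $\pi z$. Let $\mathbf o'$ be the output for that cube which agrees with $\mathbf o$ on $\mathcal I$. Then $\|z'\|\le\|z\|$ and $\|\pi(z-z')\|\le h$. By (6),
$$\Gamma(z-z')\le2wh^2+8K\lambda=2\xi^2 .$$

For $y$ supported on $\mathcal J$, put
$$E(y)=\bigotimes_{j\in\mathcal I}\theta(o_j)\otimes\bigotimes_{j\in\mathcal J}(|0\rangle+y_j).$$
We have $\|E(y)\|^2\le e^{\|y\|^2}$. Since $\log(1+t)\ge(1-\kappa)t$ for $0\le t\le2\kappa$, we also have $\|E(z)\|^2\ge e^{(1-\kappa)\|z\|^2}$. Thus every $y$ on the segment from $z'$ to $z$ satisfies
$$\|E(y)\|\le e^{\kappa K}\|E(z)\|\le e^\xi\|E(z)\| .$$
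The derivative of $E$ along this segment is $\mathsf a(z-z')E(y)$. Integrating, applying (5) and dividing by $\|E(z)\|$ gives
$$\|\theta(\mathbf o'')-\gamma_2\theta(\mathbf o')\|_{\omega'}\le\sqrt2\,e^\xi\xi\le2\xi,\qquad\gamma_2=\frac{\|E(z')\|}{\|E(z)\|}\le1+2\xi .$$

Take $\gamma=\gamma_1\min\{\gamma_2,1\}$. Together with (7), this gives $\|\theta(\mathbf o)-\gamma\theta(\mathbf o')\|_{\omega'}\le5\xi$. Since $\|v\|_\omega\le\|v\|_{\omega'}+\|(1-P)v\|$, the lemma follows from (4). ∎

## 4. Constructing the list from data

### 4.1. List-decoding algorithm

Let
$$K_0=C_0\varepsilon^{-3},\qquad K=C_1K_0,\qquad L=\lceil C_2K/\varepsilon^2\rceil,\qquad\xi=\varepsilon/14 .$$
The constants $C_0,C_1,C_2$ are large and are chosen in this order. The algorithm first computes the rough profiles of Lemma 4.1 below. It then does the following for every rough profile $\hat m$ and every shift.

1. (*Options*) For each cell $Q$, compute the set of circuits $\mathcal O_Q$ of Lemma 4.2.

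2. (*Reference*) Let $U_Q^0\in\mathcal O_Q$ minimize
$$b_Q(U)=\Delta_{Q^*}(U,\hat m)+L\,\Delta_{\partial Q}(U,\hat m).$$
Form $F$ and the vectors $\theta_Q(U)$, $U\in\mathcal O_Q$, as in Section 3.4. If $\sum_Qb_Q(U_Q^0)>K$, go to the next profile or shift.

3. (*Product search*) Apply Lemma 3.7 with the cores as registers and with $\omega$ the marginal of $F^\dagger\rho F$ on the cores. The options for $Z_Q$ are the circuits $U\in\mathcal O_Q$, with default $U_Q^0$, vectors $\theta_Q(U)$ and costs
$$c_Q(U)=b_Q(U)+\Delta_Q(U,U_Q^0).$$

4. (*Gluing*) Add $\sigma(\mathbf U)$ to the list for every selection $\mathbf U$ returned.

By Lemma 3.5, the costs in (3) satisfy the hypothesis $c\ge u$. A copy of $\omega$ is obtained by applying $F^\dagger$ to a copy of $\rho$.

### 4.2. Analysis of the algorithm

**Lemma 4.1 (Rough profiles).** *In time $\mathrm{poly}(n,1/\varepsilon,\log(1/\delta))$ one can compute $\varepsilon^{-O(1)}$ arrays with the following property. Fix $\psi=V|0\rangle\in\mathcal S_d$ with $\langle\psi|\rho|\psi\rangle\ge\varepsilon$. With probability at least $1-\delta$, one of the arrays $\hat m$ satisfies $\Delta_\Lambda(V,\hat m)\le K_0$.*

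*Proof.* The coordinates of a profile are pairs $(x,\mathsf P)$, with $\mathsf P$ a Pauli string on $\{x\}^{+3d}$. Split them into $O(1)$ classes so that, within a class, distinct pairs have sites at distance greater than $8d$.

Fix a class. Its Pauli strings can be measured together, with an outcome $X\in\{\pm1\}^p$, $p\le n$. Let $\mu_\psi$ and $\mu_\rho$ be the laws of $X$ in the two states. Under $\mu_\psi$ the coordinates are independent, since their supports are at distance greater than $2d$. So the covariance of $\mu_\psi$ is at most $I$. Its mean $\bar X$ is the corresponding part of $m(V)$.

Fidelity does not decrease under measurement. By this fact and the Cauchy–Schwarz inequality,
$$\varepsilon\le\Big(\sum_X\sqrt{\mu_\psi(X)\mu_\rho(X)}\Big)^2\le2\alpha,\qquad\text{where }\alpha=\sum_X\min\{\mu_\psi(X),\mu_\rho(X)\}.$$
Let $\nu=\min\{\mu_\psi,\mu_\rho\}/\alpha$. Then $\mu_\rho$ is a mixture in which $\nu$ has weight $\alpha\ge\varepsilon/2$. Also $\nu\le(2/\varepsilon)\mu_\psi$, so
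$$\mathbb E_\nu\,(X-\bar X)(X-\bar X)^{\mathsf T}\preceq(2/\varepsilon)I .$$

Draw $Cn^2\varepsilon^{-1}\log(n/\delta)$ samples from $\mu_\rho$, with $C$ large. By the Chernoff and Hoeffding bounds, the following holds for all classes with probability at least $1-\delta$. At least a fraction $\varepsilon/4$ of the samples come from $\nu$, and their empirical second-moment matrix about $\bar X$ is entrywise within $1/n$ of its expectation.

That matrix is then at most $(3/\varepsilon)I$. So these samples have covariance at most $(3/\varepsilon)I$, and their mean is within $\sqrt{3/\varepsilon}$ of $\bar X$. Lemma 3.1 returns $O(\varepsilon^{-2})$ vectors, one of which has squared distance $O(\varepsilon^{-2}\log^2(4/\varepsilon))=O(\varepsilon^{-3})$ from $\bar X$. Combine one vector from each class in all possible ways. ∎

A net of gates with precision $1/\mathrm{poly}(n)$ would have $n^{\mathrm{poly}(L)}$ elements in each cell. We avoid this by discretizing profiles, with a precision relative to their distance from $\hat m$.

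**Lemma 4.2 (Options).** *Given $\hat m$ and $Q$, one can compute in time $2^{\mathrm{poly}(L)}\mathrm{poly}(\log n)$ a nonempty set $\mathcal O_Q$ of at most $2^{\mathrm{poly}(L)}\log n$ depth-$d$ circuits with the following property. For every depth-$d$ circuit $V$ with $\Delta_{Q^*}(V,\hat m)\le K_0$, some $U\in\mathcal O_Q$ satisfies*
$$\Delta_{Q^*}(U,V)\le\frac{\Delta_{Q^*}(V,\hat m)+1/n}L .$$

*Proof.* The restriction of a profile to $Q^*$ has $O(L^D)$ coordinates and depends only on the gates in $(Q^*)^{+4d}$. There are $2^{O(L^D)}$ layouts for these gates. For each layout, the coordinates are polynomials of bounded degree in $O(L^D)$ real variables, the real and imaginary parts of the gate entries. Unitarity is a system of quadratic equations in these variables.

Let $a$ range over the powers of $2$ in $[n^{-1/2},2\sqrt{K_0}]$. Cover the ball of radius $a$ around the restriction of $\hat m$ by $2^{\mathrm{poly}(L)}$ rational boxes of diameter at most $a/(4\sqrt L)$. For each box and layout, use Lemma 3.2 to decide whether some circuit has its restricted profile in the box. If so, locate such a circuit by bisection and round to unitary gates. The profile is Lipschitz in the gates, so $O(\log(nL))$ bits put the result within $a/(4\sqrt L)$ of the box. Let $\mathcal O_Q$ consist of these circuits and the identity.

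Given $V$, take the least $a$ with $a^2\ge\Delta_{Q^*}(V,\hat m)$. Then $a^2\le4(\Delta_{Q^*}(V,\hat m)+1/n)$. A box containing the restricted profile of $V$ supplies a circuit $U$ with $\Delta_{Q^*}(U,V)\le a^2/(4L)$. ∎

**Lemma 4.3 (A good shift).** *Suppose that $\Delta_\Lambda(V,\hat m)\le K_0$. There are a shift and a selection $\mathbf U^*$ with $U_Q^*\in\mathcal O_Q$ such that:*

1. *$\sum_Q\Delta_{Q^*}(U_Q^*,V)=O(K_0/L)$;*
2. *both $\mathbf U^*$ and $\mathbf U^0$ cost at most $K$;*
3. *every selection of cost at most $4K$ is $O(K/L)$-matched to $V$.*

*Proof.* By (G3), some shift has $\Delta_W(V,\hat m)\le4rDK_0/L$. For this shift, (G1) gives $\sum_Qb_Q(V)=O(K_0)$.

Choose each $U_Q^*$ by Lemma 4.2. There are at most $n$ cells, so part 1 follows. Next,
$$\sum_Qb_Q(U_Q^*)\le2\sum_Qb_Q(V)+2(1+L)\sum_Q\Delta_{Q^*}(U_Q^*,V)=O(K_0).$$
By minimality the same bound holds for $\mathbf U^0$. Since $\Delta_Q(U_Q^*,U_Q^0)\le2b_Q(U_Q^*)+2b_Q(U_Q^0)$, part 2 holds for $C_1$ large.

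Part 3 follows by summing $\Delta_{\partial Q}(U_Q,V)\le2(b_Q(U_Q)+b_Q(V))/L$. ∎

## 5. Proof of main theorems

**Proof of Theorem 2.** We have $K,L=\mathrm{poly}(1/\varepsilon)$. In Lemma 3.7 we may take $q=2^{L^D}$ and $M=2^{\mathrm{poly}(1/\varepsilon)}\log n$. There are $\varepsilon^{-O(1)}$ pairs of a rough profile and a shift. This gives the bound on the size of the list. The time bound follows from the inequality $(\log n)^p\le p!\,n$.

Fix $\psi=V|0\rangle$ as in the theorem, and run Lemmas 4.1 and 3.7 with failure probability $\delta/2$. Consider the array given by Lemma 4.1 and the shift given by Lemma 4.3. In that iteration, the product search returns a selection $\mathbf U'$ of cost at most $4K$ such that
$$\|\theta(\mathbf U^*)-\gamma'\theta(\mathbf U')\|_\omega\le\varepsilon/2$$
for some $|\gamma'|\le1$.

By Lemma 4.3, the selections $\mathbf U^0$, $\mathbf U^*$ and $\mathbf U'$ are all $\eta$-matched to $V$, with $\eta=O(K/L)=O(\varepsilon^2/C_2)$. Take $\Omega$ and $\chi(\cdot)$ from Lemma 3.6. For every vector $v$ on the cores,
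$$\|F(v\otimes\Omega)\|_\rho^2\le\mathrm{Tr}\big(F^\dagger\rho F\,([v]\otimes I)\big)=\|v\|_\omega^2 .$$
Hence $\|\chi(\mathbf U^*)-\gamma'\chi(\mathbf U')\|_\rho\le\varepsilon/2$.

By (2) and Lemma 3.6, both $[\psi]$ and $[\chi(\mathbf U^*)]$ are within $O(\sqrt\eta)$ of $\sigma(\mathbf U^*)$ in trace norm. For $C_2$ large, there is therefore a phase $e^{i\phi}$ with $\|\psi-e^{i\phi}\chi(\mathbf U^*)\|\le\varepsilon/2$. For $C_2$ large, Lemma 3.6 also gives $\|\sigma(\mathbf U')-[\chi(\mathbf U')]\|_1\le\varepsilon$. The theorem holds with $\sigma=\sigma(\mathbf U')$, $\chi=\chi(\mathbf U')$ and $\gamma=e^{i\phi}\gamma'$. ∎

**Proof of Theorem 1.** Apply Theorem 2 with accuracy $\varepsilon'=\varepsilon/5$ and failure probability $\delta/2$, and add $[0]$ to the list. For every member $\sigma$, estimate $\mathrm{Tr}(\sigma\rho)$ and $\mathrm{Tr}(\sigma^2)$ to within $\varepsilon'$ by swap tests, with total failure probability $\delta/2$. Among the members whose estimated purity is at least $1-3\varepsilon'$, return one with the largest estimated overlap. The state $[0]$ always qualifies, and the output has purity at least $1-4\varepsilon'$.

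If $\mathrm{OPT}_d(\rho)<\varepsilon'$, nothing remains to be proved. Otherwise let $\psi$ be optimal, and take $\sigma$ and $\chi$ from Theorem 2. Then $\mathrm{Tr}(\sigma^2)\ge1-2\varepsilon'$, so $\sigma$ qualifies. Also $\|\chi\|_\rho\ge\|\psi\|_\rho-\varepsilon'$, so
$$\mathrm{Tr}(\sigma\rho)\ge\|\chi\|_\rho^2-\varepsilon'\ge\mathrm{OPT}_d(\rho)-3\varepsilon' .$$
The estimation errors cost a further $2\varepsilon'$. ∎

**Proof of Theorem 3.** Write $\rho=\sum_ip_i[\psi_i]$, and let $\zeta=\varepsilon/(16\sqrt k)$. Apply Theorem 2 with accuracy $\varepsilon'=\zeta^3/k$ and failure probability $\delta/(2k)$, and add $[0]$ to the list.

Suppose that $p_i\ge\zeta/k$. Then the theorem applies to $\psi_i$. Since $\rho\succeq p_i[\psi_i]$, it gives
$$\sqrt{p_i}\,\big|1-\gamma\langle\psi_i|\chi\rangle\big|\le\varepsilon' .$$
Hence $|\langle\psi_i|\chi\rangle|\ge1-\zeta^2$, and some member of the list is within $4\zeta$ of $[\psi_i]$ in trace norm. The other components have total weight at most $\zeta$.

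Consider all mixtures of $k$ members of the list whose weights are multiples of $1/\lceil k/\zeta\rceil$. There are $(2\log n)^{\mathrm{poly}(k/\varepsilon)}$ of them, and one is within $7\zeta$ of $\rho$ in trace norm. Estimate $\|\rho-\hat\rho\|_2^2$ to within $\zeta^2$ for each of them by swap tests, with total failure probability $\delta/2$, and return a minimizer. It satisfies $\|\rho-\hat\rho\|_2\le8\zeta$.

The matrix $\rho-\hat\rho$ has trace zero and at most $k$ positive eigenvalues. Therefore $\|\rho-\hat\rho\|_1\le2\sqrt k\cdot8\zeta=\varepsilon$. ∎

**Proof of Corollary 2.1.** Run Theorem 1 with accuracy $\varepsilon/3$. Estimate the overlap of the output with $\rho$ to within $\varepsilon/4$, and compare the estimate with $a-2\varepsilon/3$. ∎

**Proof of Proposition 2.2.** Bakshi et al. [3] prove the following. If one can efficiently find, with probability at least $0.01$, a product state whose overlap with a given $p$-qubit state $\rho_0$ is optimal up to $1/\mathrm{poly}(p)$, then $\mathsf{NP}\subseteq\mathsf{BQP}$.

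Place the qubits of $\rho_0$ at mutual distance greater than $2t$ in a box of size $\mathrm{poly}(p)$, and put $|0\rangle$ on the other sites. Call the result $\rho$. Then $\mathrm{OPT}_d(\rho)$ is at least the best product overlap $f$ of $\rho_0$.

The marginal $\sigma_0$ of any $\sigma\in\mathcal R_t$ on the $p$ marked sites is a product of one-qubit states. These can be computed from the circuit. For a successful output, $\mathrm{Tr}(\sigma_0\rho_0)\ge\mathrm{Tr}(\sigma\rho)\ge f-\varepsilon$. Sample a pure product state from the spectral decompositions of the factors of $\sigma_0$. Its overlap with $\rho_0$ never exceeds $f$ and has mean at least $f-\varepsilon$. So it is at least $f-2\varepsilon$ with probability at least $1/2$. Take $\varepsilon=1/\mathrm{poly}(p)$. ∎

## 6. Concluding remarks

Three questions remain open.

- Our learner is not proper. As in the realizable algorithm of [14], the output is deeper than the comparator by a factor $2D+1$ and uses ancillas. We do not know whether the ancillas can be removed at constant depth.
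- We have not optimized the polynomial in $1/\varepsilon$ in the exponent, and its degree grows with $D$. Proposition 2.2 does not exclude time $\mathrm{poly}(n,1/\varepsilon)$ if the output may be an arbitrary polynomial-size circuit.
- The lattice is used for the covering (1) and for the thin walls in (G3). The argument does not extend as it stands to expanders or to all-to-all connectivity.
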